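\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\F}{\mathbb{F}_p}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{observation}[claim]{Observation}
\newtheorem{notation}[claim]{Notation}

\title{Cyclic Symmetry, Rainbow Partitions, and\\ Rota's Basis Conjecture with One Extra Column}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given $n$ bases of a matroid of rank $n$, a \emph{transversal basis} is a basis that takes one element from each of them.
Rota's basis conjecture, which is the square case of the Wide Partition Conjecture, asserts that $n$ transversal bases can cover all $n^2$ elements.
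Montgomery and Sauermann showed that $(1+o(1))n$ are enough.
We prove that $n+1$ are enough, for every matroid and every $n$. Any smaller bound would be the conjecture itself.
The proof uses a cyclic group of prime order acting on a tensor power of the Orlik--Solomon algebra, together with an exchange argument that reduces every $n$ to a prime.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Place an element of a matroid in each cell of a Young diagram, in such a way that every row is independent. The Wide Partition Conjecture of Chow, Fan, Goemans and Vondr\'ak~\cite{chow2003} predicts the shapes for which the entries of each row can always be permuted to make every column independent. Allsop, Kotlar and Wanless~\cite{akw} recently proved it for free matroids and diagrams with three row lengths. Here we allow an arbitrary matroid and consider the square diagram. This is the case from which the Wide Partition Conjecture arose, and it is due to Rota~\cite{rota94}:

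\begin{conjecture}\label{conj:rota}
Let $B_1,\ldots,B_n$ be bases of a matroid of rank $n$. There is an $n\times n$ array in which row $i$ consists of the elements of $B_i$ and every column is a basis.
\end{conjecture}

By introducing parallel copies of repeated elements, we may and shall assume that the $B_i$ are disjoint. All matroids are finite, and $r$ denotes the rank function.

\begin{definition}\label{def:rainbow}
Suppose that a set of matroid elements is partitioned into classes, called \emph{rows}. A subset is \emph{rainbow} if it has at most one element in each row. A \emph{transversal basis} is a basis with exactly one element in each row.
\end{definition}

When the rows are $B_1,\ldots,B_n$, the augmentation axiom extends any rainbow independent set, one missing row at a time, to a transversal basis. So the elements can be covered by $k$ transversal bases if and only if they can be partitioned into $k$ rainbow independent sets, where we allow empty parts. Conjecture~\ref{conj:rota} says that $k=n$ is possible. Aharoni and Berger~\cite{ab} obtained $k=2n$, and the Polymath~12 project~\cite{polymath} obtained $k=2n-2$. The best bound that we know of in the literature is $k=(1+o(1))n$, due to Montgomery and Sauermann~\cite{ms}; see~\cite{ampsz} for an algorithmic version. Our main result is that $k=n+1$ is always possible:

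\begin{theorem}\label{thm:main}
Let $n\ge1$ and let $B_1,\ldots,B_n$ be bases of a matroid of rank $n$. There is an $n\times(n+1)$ array in which row $i$ consists of the elements of $B_i$ and one empty cell, and every column is independent. Equivalently, $B_1\cup\cdots\cup B_n$ can be covered by $n+1$ transversal bases.
\end{theorem}

We do not remove the last column, so Conjecture~\ref{conj:rota} remains open. Our tool for proving Theorem~\ref{thm:main} is a partition theorem in which the number of columns is prime and the rows are arbitrary sets.

\begin{definition}\label{def:sparse}
A set $E$ of matroid elements is \emph{$k$-sparse} if $|A|\le k\,r(A)$ for every $A\subseteq E$.
\end{definition}

Any subset of a union of $k$ independent sets is $k$-sparse.

\begin{theorem}\label{thm:prime}
Let $p$ be a prime, and let $E$ be a $p$-sparse set that is partitioned into rows of size at most $p-1$. Then $E$ can be partitioned into $p$ rainbow independent sets.
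\end{theorem}

If $n+1$ is prime, this gives Theorem~\ref{thm:main} at once. Otherwise we apply it twice, with the largest prime $p\le n$. The first application produces $p$ bases that together are close to being transversal. We correct $n+1-p$ of them and set them aside, in such a way that the remaining elements form a $p$-sparse set. The second application partitions that set.

One half of the proof of Theorem~\ref{thm:prime} adapts an idea from topological combinatorics. It is a polynomial form of the chessboard complex argument behind the optimal coloured Tverberg theorem of Blagojevi\'c, Matschke and Ziegler~\cite{bmz} (see also Vre\'cica and \v{Z}ivaljevi\'c~\cite{vz}), and it compares equivariant maps as in Dold's theorem~\cite{dold}. The other half brings in the matroid through the algebra of Orlik and Solomon~\cite{os}.

There are two other main lines of work on Conjecture~\ref{conj:rota}. The first looks for many disjoint transversal bases: following~\cite{bkps,pokrovskiy}, it was shown in~\cite{ms} that there are $(1-o(1))n$ of them. The second uses determinant identities and applies to vector spaces. In characteristic zero it proves the conjecture for $n=p\pm1$, where $p$ is an odd prime~\cite{rota94,drisko,glynn}. Ercan~\cite{ercan} has recently developed it further for regular matroids and for arrangements with repeated elements. Our argument needs no representation of the matroid.

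Section~\ref{sec:prime} contains the proof of Theorem~\ref{thm:prime}. In Section~\ref{sec:split} we divide the elements of the square between two blocks of columns. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Section~\ref{sec:discussion} explains what stands in the way of removing the extra column.

\section{A prime number of columns}\label{sec:prime}

In this section $p$ is a fixed prime, all vector spaces are over $\F$, and $G$ is the cyclic group of order $p$. A \emph{labelling} of a set $A$ is a function $x\colon A\to\F$, and its \emph{columns} are the $p$ sets $x^{-1}(j)$.

\begin{notation}
For a linearly ordered finite set $K$, let $\Lambda(K)$ be the exterior algebra with generators $e_j$ of degree $1$, for $e\in K$ and $j\in\F$. Let $\partial$ be the antiderivation with $\partial e_j=1$, so that $\partial^2=0$. A generator of $G$ acts by $e_j\mapsto e_{j+1}$, and this action commutes with $\partial$. We identify a labelling $x$ of $A\subseteq K$ with the monomial $\prod_{e\in A}e_{x(e)}$, taken in the order of $K$. These monomials span a subcomplex $C(K)$, whose part of degree $d$ is denoted by $C_d(K)$. Let $Z(K)$ be the kernel of $\partial$ on $C_{|K|}(K)$.
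\end{notation}

By reading off coefficients, we regard an element of $C_{|K|}(K)$ as a function $\F^K\to\F$, and hence as a polynomial in variables $(x_e)_{e\in K}$ of degree at most $p-1$ in each variable. Then $G$ acts by translating all the variables simultaneously.

\begin{observation}\label{obs:complex}
The complex $C(K)$ has the following properties.
\begin{enumerate}
\item[(i)] For $d\ge1$, the $\F G$-module $C_d(K)$ is free.
\item[(ii)] Every cycle of degree less than $|K|$ is a boundary.
\item[(iii)] $Z(K)$ consists of the polynomials of degree at most $p-2$ in each variable.
\end{enumerate}
\end{observation}

\begin{proof}
The group $G$ permutes the labellings of a nonempty set freely, which gives (i). For $A\subseteq K$, multiplication is an equivariant isomorphism of complexes
\begin{equation}\label{eq:tensor}
C(A)\otimes C(K\setminus A)\cong C(K).
\end{equation}
Thus $C(K)$ is the tensor product of $|K|$ copies of the two-term complex $\F^{\,p}\to\F$ that sums the values of a function on $\F$. This map is surjective. Its kernel has basis $1,x,\ldots,x^{p-2}$, because $\sum_{j\in\F}j^a=0$ for $0\le a\le p-2$. Now (ii) and (iii) follow from the K\"unneth formula.
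\end{proof}

\begin{definition}
A map between complexes of $\F G$-modules with degree zero part $\F$ is \emph{admissible} if it is $\F G$-linear, preserves degrees, commutes with $\partial$, and sends $1$ to $1$.
\end{definition}

Admissible maps into $C(K)$ can be built one degree at a time. Suppose that $\varphi$ has been defined below degree $d$, where $1\le d\le|K|$, and that the source is free in degree $d$. For each free generator $x$, the element $\varphi(\partial x)$ is a cycle of degree $d-1$. By Observation~\ref{obs:complex}(ii) we can choose $\varphi(x)$ so that
\begin{equation}\label{eq:extend}
\partial\varphi(x)=\varphi(\partial x),
\end{equation}
and then extend $\F G$-linearly.

Theorem~\ref{thm:prime} will follow from two claims. The first involves only the matroid, and the second involves only the rows.

\begin{claim}\label{claim:matroid}
Let $M$ be a matroid whose ground set $K$ is $p$-sparse. There is an admissible map $\varphi\colon C(K)\to C(K)$ such that $\varphi(x)=0$ for every labelling $x$ of $K$ that has a dependent column.
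\end{claim}

\begin{proof}
We use induction on $|K|$, the case $K=\emptyset$ being trivial.

\medskip\noindent{\bf Case (i):} Some nonempty proper subset $A$ of $K$ satisfies $|A|=p\,r(A)$.

The set $A$ is $p$-sparse in the restriction $M|A$. Also, $K\setminus A$ is $p$-sparse in the contraction $M/A$, since for $X\subseteq K\setminus A$ we have
\[
|X|=|X\cup A|-|A|\le p\big(r(X\cup A)-r(A)\big).
\]
Using \eqref{eq:tensor}, let $\varphi$ be the tensor product of the maps that induction provides for $M|A$ and $M/A$. If a column $X$ of $x$ is dependent in $M$, then $X\cap A$ is dependent in $M|A$ or $X\setminus A$ is dependent in $M/A$. In either event $\varphi(x)=0$.

\medskip\noindent{\bf Case (ii):} Every nonempty proper subset $A$ of $K$ satisfies $|A|<p\,r(A)$.

For $X\subseteq K$ and $j\in\F$, write $X_j=\prod_{e\in X}e_j$. Let $\mathcal I$ be the ideal of $\Lambda(K)$ generated by all $X_j$ and $\partial X_j$, where $X$ is a circuit and $j\in\F$. This ideal is graded, and is stable under $\partial$ and $G$. Sparsity excludes loops, so $\mathcal I$ vanishes in degree zero. (The quotient $\Lambda(K)/\mathcal I$ is the $p$-th tensor power of the Orlik--Solomon algebra of $M$.) Let $\pi\colon C(K)\to\Lambda(K)/\mathcal I$ be the natural map. It sends every labelling with a dependent column to zero.

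Define the \emph{type} of a nonzero monomial in $\Lambda(K)$ to be the tuple of flats $(\cl(A_0),\ldots,\cl(A_{p-1}))$, where $A_j$ is the set of those $e$ for which $e_j$ occurs in the monomial. If $X$ is a circuit, then $\cl(X\setminus\{e\})=\cl(X)$ for all $e\in X$, so all terms of $\partial X_j$ have the same type. Moreover, the type of a nonzero product of monomials is determined by the types of its factors. Hence $\mathcal I$ is spanned by elements that each involve a single type. It follows that $\Lambda(K)/\mathcal I$ is a direct sum of subspaces indexed by types. The group $G$ permutes these subspaces by shifting the types cyclically.

Let $D$ be the complex with $D_d=\pi(C_d(K))$ for $d<|K|$, and $D_d=0$ otherwise. We show that $D_d$ is free for $0<d<|K|$. It is spanned by images of monomials, so it too is the direct sum of its parts of each type. Consider a labelling $x$ of a set $A$ of size $d$, with $\pi(x)\ne0$. Its columns are independent. If they all had the same closure $F$, then $|A|=p\,r(F)=p\,r(A)$, contrary to the assumption of this case. So no type that occurs in $D_d$ is fixed by $G$. As $p$ is prime, $G$ permutes these types freely, and $D_d$ is free.

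By \eqref{eq:extend}, there is an admissible map $\chi\colon D\to C(K)$. Put $\varphi=\chi\pi$ in degrees less than $|K|$. In degree $|K|$, take one labelling $x$ from each $G$-orbit. If $x$ has a dependent column, then $\pi(\partial x)=\partial\pi(x)=0$. Thus $\varphi(\partial x)=0$, and we satisfy \eqref{eq:extend} by setting $\varphi(x)=0$. For every other representative, choose any solution of \eqref{eq:extend}. Labellings in the same orbit have the same columns up to order, so the resulting map is as required.
\end{proof}

\begin{claim}\label{claim:rows}
Let $E$ be a nonempty set partitioned into rows of size exactly $p-1$. There is a linear combination $z$ of labellings of $E$ with rainbow columns such that $\varphi(z)\ne0$ for every admissible map $\varphi\colon C(E)\to C(E)$.
\end{claim}

\begin{proof}
Define
\[
z=\prod_{\text{rows }R}\ \prod_{\substack{e,f\in R\\ e<f}}(x_f-x_e).
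\]
This function is nonzero exactly at the labellings with rainbow columns. It is $G$-invariant, and it lies in $Z(E)$ by Observation~\ref{obs:complex}(iii).

Let $\Gamma$ be the group of permutations of the variables that preserve each row, and consider the operator $\sum_{\gamma\in\Gamma}\sgn(\gamma)\gamma$ on polynomials. It annihilates any monomial in which two variables from one row have the same exponent. In any other monomial of $Z(E)$, the exponents in each row are $0,\ldots,p-2$ in some order, so its image is $\pm z$ by the Vandermonde formula. We may therefore define a linear functional $\lambda$ on $Z(E)$ by
\[
\sum_{\gamma\in\Gamma}\sgn(\gamma)\,\gamma w=\lambda(w)\,z.
\]
The action of $G$ commutes with that of $\Gamma$ and fixes $z$, so $\lambda(gw)=\lambda(w)$ for all $g\in G$. Since $|\Gamma|$ is a power of $(p-1)!$, we also have
\begin{equation}\label{eq:lambda}
\lambda(z)=|\Gamma|\ne0\quad\text{in }\F.
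\end{equation}

Now let $\varphi$ be admissible, and put $\theta=\varphi-\mathrm{id}$ and $N=|E|$. We construct $\F G$-linear maps $h_d\colon C_d(E)\to C_{d+1}(E)$ for $0\le d<N$ such that
\begin{equation}\label{eq:homotopy}
\theta=\partial h_d+h_{d-1}\partial\quad\text{on }C_d(E).
\end{equation}
As $\theta(1)=0$, we can start with $h_{-1}=h_0=0$. If $1\le d\le N$ and \eqref{eq:homotopy} holds in degree $d-1$, then
\[
\partial(\theta-h_{d-1}\partial)=(\theta-\partial h_{d-1})\partial=h_{d-2}\partial^2=0\quad\text{on }C_d(E).
\]
So the map $\psi_d=\theta-h_{d-1}\partial$ takes $C_d(E)$ into the cycles. If $d<N$, then parts (i) and (ii) of Observation~\ref{obs:complex} allow us to choose $h_d$ with $\partial h_d=\psi_d$. At $d=N$ we are left with an $\F G$-linear map $\psi_N\colon C_N(E)\to Z(E)$. Since $\partial z=0$, it satisfies $\psi_N(z)=\varphi(z)-z$.

Being an invariant element of a free module, $z$ has the form $\sum_{g\in G}gy$ for some $y\in C_N(E)$. Therefore
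\[
\lambda(\varphi(z)-z)=\sum_{g\in G}\lambda\big(g\psi_N(y)\big)=p\,\lambda(\psi_N(y))=0.
\]
By \eqref{eq:lambda}, $\varphi(z)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
We may assume that $E$ is nonempty and is the whole ground set. Adding new coloops preserves sparsity, so we may also assume that each row has size $p-1$. Take $\varphi$ from Claim~\ref{claim:matroid} and $z$ from Claim~\ref{claim:rows}. Since $\varphi(z)\ne0$, some labelling $x$ with rainbow columns has $\varphi(x)\ne0$. All columns of $x$ are then independent.
\end{proof}

\section{Splitting the square into two blocks}\label{sec:split}

From now on, $B_1,\ldots,B_n$ are disjoint bases of a matroid $M$ of rank $n$, and $E$ is their union. As with the allocations of~\cite{akw}, we first decide which block of columns each element belongs to, without choosing its cell. We need the multiple exchange theorem of Greene~\cite{greene}:

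\begin{theorem}\label{thm:greene}
If $A$ and $B$ are disjoint bases and $X\subseteq A$, then there is $Y\subseteq B$ with $|Y|=|X|$ such that $(A\setminus X)\cup Y$ and $(B\setminus Y)\cup X$ are both bases.
\end{theorem}

\begin{theorem}\label{thm:split}
Let $n=p+h$, where $p\ge1$ and $h\ge0$ are integers. Then $E$ has a partition into sets $E'$ and $E''$ such that $E'$ is a union of $p$ disjoint bases, $E''$ is a union of $h$ disjoint bases, and $|E'\cap B_i|=p$ for every $i$.
\end{theorem}

\begin{proof}
We may assume that $h\ge1$. Cut the real interval $[0,hp)$ into half-open intervals $I_1,\ldots,I_h$ of length $p$. Cut it a second time into half-open intervals $I_{h+1},\ldots,I_n$ of length $h$. List the nonempty intersections $I_a\cap I_b$, with $a\le h<b$, from left to right. Each intersection starts at the left endpoint of $I_a$ or of $I_b$. So at least one of its two indices has not appeared earlier in the list.

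We maintain a partition of $E$ into bases $A_1,\ldots,A_n$, starting from $A_i=B_i$, and perform one exchange for each intersection in turn. Suppose that the current intersection has length $\ell$ and indices $i,i'$, where $i'$ has not appeared before. Then $A_{i'}=B_{i'}$. Choose $X\subseteq A_i\cap B_i$ of size $\ell$. This is possible because the intersections involving $I_i$ have total length at most $n$. By Theorem~\ref{thm:greene}, we can exchange $X$ for a subset of $A_{i'}$ so that both sets remain bases.

In each exchange, both of the bases involved give up only elements that they contained at the start. Hence, at the end, $A_a$ has sent exactly $p$ elements of $B_a$ to $A_{h+1}\cup\cdots\cup A_n$ for each $a\le h$. Likewise, $A_b$ has sent exactly $h$ elements of $B_b$ to $A_1\cup\cdots\cup A_h$ for each $b>h$, and has kept the other $p$. We take $E'=A_{h+1}\cup\cdots\cup A_n$ and $E''=A_1\cup\cdots\cup A_h$.
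\end{proof}

\section{Squares with one extra column}\label{sec:main}

We now prove Theorem~\ref{thm:main}. To avoid a clash with matroid terminology, a set of pairwise nonadjacent vertices in a graph will be called \emph{stable}. Three classical results are needed.
\begin{itemize}
\item Rado~\cite{rado}: a family of subsets of a matroid has an independent transversal if, for every $k$, the union of any $k$ of the subsets has rank at least $k$.
\item Tur\'an~\cite{turan}: a graph with $v$ vertices and at most $m$ edges has a stable set of size at least $v^2/(v+2m)$. Also, the only triangle-free graph on $7$ vertices with at least $12$ edges is $K_{3,4}$.
\item Nagura~\cite{nagura}: for $x\ge25$ there is a prime strictly between $x$ and $6x/5$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must partition $E$ into $n+1$ rainbow independent sets. Let $p$ be the largest prime not exceeding $n+1$. If $p=n+1$, then Theorem~\ref{thm:prime} applies directly. So assume that $n=p+h$ with $h\ge0$, and take $E'$ and $E''$ from Theorem~\ref{thm:split}.

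The union of any $k$ of the sets $B_i\cap E'$ has $pk$ elements. Since $E'$ is $p$-sparse, this union has rank at least $k$. By Rado's theorem, $E'$ contains a transversal basis $T$. Apply Theorem~\ref{thm:prime} to $E'$, using as rows the $n$ sets $(B_i\cap E')\setminus T$, each of size $p-1$, and the $n$ one-element subsets of $T$. This partitions $E'$ into independent sets $C_1,\ldots,C_p$. As $|E'|=pn$, they are all bases.

For the rest of the proof, the rows are again $B_1,\ldots,B_n$. The sets $S_j=C_j\setminus T$ are rainbow and independent, and together they contain $p-1$ elements of each row. Therefore each row is missed by exactly one of them. Extend each $S_j$ to a transversal basis $T_j\subseteq E$, without regard to the other extensions. Exactly $n$ elements $u_1,\ldots,u_n$ are added in total, where $u_i\in B_i$ is added to the set that misses $B_i$. In particular, the added elements are distinct.

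Let $H$ be the graph on $\{1,\ldots,p\}$ in which distinct vertices $j$ and $j'$ are adjacent when $T_j\cap T_{j'}\ne\emptyset$. Every edge arises from some $u_i$ that was added to one of $S_j,S_{j'}$ and belongs to the other. Each $u_i$ gives rise to at most one edge, so $H$ has at most $n$ edges.

\begin{claim}\label{claim:remainder}
Let $W$ be a stable set of $H$, and put
\[
R=E\setminus\bigcup_{j\in W}T_j\qquad\text{and}\qquad J=T\cap\bigcup_{j\in W}C_j.
\]
Then $R$ has exactly $n-|W|$ elements in each row, $J$ is independent, and $R\setminus J$ is contained in a union of $n-|W|$ bases.
\end{claim}

\begin{proof}
The transversal bases $T_j$ with $j\in W$ are disjoint, which gives the first assertion. The second holds because $J\subseteq T$. For $j\in W$ we have $C_j\setminus J=S_j\subseteq T_j$. Hence $R\setminus J$ lies in $E''\cup\bigcup_{j\notin W}C_j$, which is a union of $h+p-|W|$ bases.
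\end{proof}

Suppose that $H$ has a stable set $W$ of size $h+1$. By Claim~\ref{claim:remainder}, the set $R$ has $p-1$ elements in each row and is covered by $p-1$ bases together with the independent set $J$. So $R$ is $p$-sparse, and Theorem~\ref{thm:prime} partitions it into $p$ rainbow independent sets. Adding the sets $T_j$ with $j\in W$ gives a partition of $E$ into $p+h+1=n+1$ rainbow independent sets. The next claim therefore completes the proof for all but one value of $n$.

\begin{claim}\label{claim:stable}
If $n\ne9$, then $H$ has a stable set of size $h+1$.
\end{claim}

\begin{proof}
Let $p'$ be the next prime after $p$. Then $p'\ge n+2$, so $h\le p'-p-2$. If $p\ge25$, Nagura's theorem gives $h<p/5$. The primes below $25$ that allow $h>0$ are $7$, $13$, $19$ and $23$, and for these $h$ is at most $2$, $2$, $2$ and $4$, respectively. Thus $h\le p/4$ unless $p=7$ and $h=2$, which is the case $n=9$. By Tur\'an's theorem, $H$ has a stable set of size at least
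\[
\frac{p^2}{p+2n}=\frac{p^2}{3p+2h}\ge\frac{2p}{7}>h.\qedhere
\]
\end{proof}

It remains to treat $n=9$, where $p=7$, under the assumption that $H$ has no stable set of size $3$. The complement of $H$ is then triangle-free and has at least $21-9=12$ edges. So $H$ is the disjoint union of $K_3$ and $K_4$, and the nine elements $u_i$ correspond bijectively to its nine edges. Direct each edge away from the vertex $j$ for which the corresponding $u_i$ was added to $S_j$. The out-degree of $j$ is then $9-|S_j|=|C_j\cap T|$. The two components have average out-degrees $1$ and $3/2$, so each contains a vertex of out-degree at most $1$. Let $W$ consist of one such vertex from each component, and take $R$ and $J$ from Claim~\ref{claim:remainder}. Then $|J|\le2$, and $R$ has $7$ elements in each row.

For $A\subseteq R$, put $\ex(A)=|A|-7r(A)$, and call $A$ \emph{overfull} if $\ex(A)\ge1$. By Claim~\ref{claim:remainder},
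\begin{equation}\label{eq:excess}
\ex(A)\le|A\cap J|\le\min(2,r(A)),
\end{equation}
and submodularity of the rank function gives
\begin{equation}\label{eq:super}
\ex(A\cap A')+\ex(A\cup A')\ge\ex(A)+\ex(A').
\end{equation}

\begin{claim}\label{claim:chain}
Suppose that $P\subseteq Q\subseteq R$, with $\ex(P)\ge0$ and $\ex(Q)\ge0$. There is a transversal basis $X\subseteq R$ with $|X\cap P|=r(P)$ and $|X\cap Q|=r(Q)$.
\end{claim}

\begin{proof}
Let $r'$ be the rank function of $M'=(M|P)\oplus\big((M|Q)/P\big)\oplus\big((M|R)/Q\big)$. For $A\subseteq R$, \eqref{eq:excess} gives
\[
|A|-7r'(A)=\ex(A\cap P)+\big(\ex((A\cap Q)\cup P)-\ex(P)\big)+\big(\ex(A\cup Q)-\ex(Q)\big)\le6.
\]
So the $7k$ elements of $R$ in any $k$ rows have rank at least $k$ in $M'$. By Rado's theorem, the nine sets $B_i\cap R$ have a transversal $X$ that is independent in $M'$, and hence in $M$. Both matroids have rank at most $9$, so $X$ is a basis of both. In particular, it contains a basis of each summand of $M'$.
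\end{proof}

\begin{claim}\label{claim:nine}
Some transversal basis $X\subseteq R$ meets every overfull set.
\end{claim}

\begin{proof}
If no set is overfull, use Claim~\ref{claim:chain} with $P=Q=\emptyset$. Otherwise, let $Q$ be inclusion-minimal among the sets that maximise $\ex$. By \eqref{eq:super}, $\ex(A\cap Q)\ge\ex(A)$ for every $A\subseteq R$. So it is enough to meet the overfull subsets of $Q$.

\medskip\noindent{\bf Case (i):} Every overfull subset of $Q$ has rank $r(Q)$.

For such a subset $A$, we have $|Q\setminus A|=\ex(Q)-\ex(A)<r(Q)$ by \eqref{eq:excess}. Claim~\ref{claim:chain}, with $P=\emptyset$, gives a transversal basis with $r(Q)$ elements in $Q$. It must meet $A$.

\medskip\noindent{\bf Case (ii):} Some overfull subset of $Q$ has rank less than $r(Q)$.

Let $P$ be a minimal such subset. Then $r(P)\ge1$ by \eqref{eq:excess}, and no proper subset of $P$ is overfull. Suppose that $A\subseteq Q$ is overfull and does not contain $P$. Then $\ex(A\cap P)\le0$, so $\ex(A\cup P)\ge2$ by \eqref{eq:super}. By \eqref{eq:excess} and the choice of $Q$, it follows that $A\cup P=Q$. Thus every overfull subset of $Q$ contains $P$ or contains $Q\setminus P$. The basis given by Claim~\ref{claim:chain} meets both of these sets, since $0<r(P)<r(Q)$.
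\end{proof}

With $X$ as in Claim~\ref{claim:nine}, the set $R\setminus X$ is $7$-sparse and has $6$ elements in each row. Theorem~\ref{thm:prime} partitions it into $7$ rainbow independent sets. Together with $X$ and the two bases $T_j$ with $j\in W$, these form the required $10$ sets.
\end{proof}

Arndt, Moseley, Pruhs and Zlatin~\cite{ampz} consider a generalisation of Conjecture~\ref{conj:rota}, which says that $m$ disjoint bases of a matroid of rank $s$ can be partitioned into $\max(m,s)$ rainbow independent sets. This too holds with one extra set, as a case of the following.

\begin{corollary}\label{cor:diagram}
Suppose that a Young diagram with at most $n$ rows and at most $n$ columns is filled with elements of a matroid so that each row is independent. Then its entries can be partitioned into $n+1$ rainbow independent sets.
\end{corollary}

\begin{proof}
Complete the diagram to an $n\times n$ square by adding new coloops, and truncate the enlarged matroid to rank $n$. Each row is now a basis, so Theorem~\ref{thm:main} applies. After the new elements are deleted, the resulting sets are independent in the original matroid.
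\end{proof}

\section{Discussion: removing the last column}\label{sec:discussion}

If Theorem~\ref{thm:prime} held for rows of size $p$, then Conjecture~\ref{conj:rota} would follow for every prime $n$. A known example shows that it does not; the version with three columns is due to McDiarmid (see~\cite{chow2009}). Take the complete graph on $\{1,2,3,4\}$ and replace each edge at vertex $4$ by $p-1$ parallel edges. The $3p$ edges form a $p$-sparse set in the cycle matroid. For $i=1,2,3$, let row $i$ consist of the copies of the edge $i4$ and the edge disjoint from them. A partition into $p$ rainbow independent sets would consist of spanning trees. Every rainbow spanning tree is a star, and so uses an even number of edges of the triangle $123$. That triangle has three edges, so no such partition exists.

A proof of Conjecture~\ref{conj:rota} must therefore use more than sparsity and the sizes of the rows. We have used the fact that the rows are bases in only two places: to split the square in Theorem~\ref{thm:split}, and to extend the sets $S_j$ to transversal bases. Both serve to pass from $n$ to a prime, and neither costs a column. The extra column comes from Claim~\ref{claim:rows}, where a row of size $p$ would give a Vandermonde polynomial of degree $p-1$ in each variable, which lies outside $Z(E)$. It would be interesting to find a replacement for the cycle $z$ that takes the independence of the rows into account.

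For the Wide Partition Conjecture there is a further difficulty. Our argument needs a group that permutes the columns, and in a general Young diagram only columns of equal length are interchangeable. We do not know whether, for every wide diagram and every matroid, one additional cell at the end of each row is enough to make all the columns independent.

\end{document}
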